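# The genus of singular Fano threefolds of Picard rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fano–Iskovskikh bound $g\le 12$ holds for every $\mathbb Q$-factorial log terminal Fano threefold of Picard rank one and Fano index one. The bound drops to $10$ if the threefold is singular, to $8$ if it is not Gorenstein, and to $5$ if it is not canonical. All four bounds are sharp. Consequently, of the 5328 semistable Hilbert series of genus at least $9$ in the Graded Ring Database, exactly three belong to such threefolds. We also complete the classification of $\mathbb Q$-Fano threefolds of Picard rank one and genus at least $22$.

## 1 Introduction

In this paper we determine how many anticanonical sections a singular Fano threefold can have when its anticanonical class generates the class group modulo torsion. The main tool is a sharp bound on linear systems that are too singular to consist of K3 surfaces. Every singular point produces such a system at the cost of at most five linear conditions. This has three consequences:

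- the high-genus region of the Graded Ring Database contains no non-Gorenstein threefold of Picard rank one and index one;
- the classical genus bound extends to log terminal threefolds, which do not form a bounded family;
- the $\mathbb Q$-Fano threefolds of Picard rank one and largest genus are known for every Fano index.

### Outline

We work over $\mathbb C$. A *Fano threefold* is a normal projective threefold $X$ with log terminal singularities and $-K_X$ ample. It is *$\mathbb Q$-Fano* if it is terminal and $\mathbb Q$-factorial. Its *genus* is $g=h^0(-K_X)-2$.

The Graded Ring Database (GRDB) lists candidate Hilbert series of Fano threefolds with canonical singularities, and the central problem is to decide which candidates occur [BKR]. Heuberger [He] used Laurent inversion to construct 54 families of codimension at least 20, so the far end of the database is populated. We ask whether it contains threefolds of Picard rank one, the ones that arise as end points of the minimal model program.

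**Definition 1.1.** A Fano threefold has *rank one* if $\operatorname{Cl}X$ has rank one, that is, if it is $\mathbb Q$-factorial of Picard rank one. Let $\deg\colon\operatorname{Cl}X\to\mathbb Z$ be the surjection that is positive on ample classes. The *index* is $q=\deg(-K_X)$. As in [T2], $X$ is *primary* if $q=1$. Torsion in $\operatorname{Cl}X$ is allowed.

**Theorem 1.2.** *Let $X$ be a primary Fano threefold. Then the following bounds hold, and each is attained.*

| $X$ | $h^0(-K_X)\le$ | $g\le$ |
|---|---|---|
| arbitrary | 14 | 12 |
| singular | 12 | 10 |
| not Gorenstein | 10 | 8 |
| not canonical | 7 | 5 |

For smooth $X$ this is the theorem of Fano and Iskovskikh [IP], which we use. Mukai [Mu] treats the Gorenstein canonical case by vector bundles.

For terminal non-Gorenstein $X$, the closest results are Takagi's. He obtained $g\le8$ when $2K_X$ is Cartier [T1], and for cyclic quotient singularities *assuming* that $|-K_X|$ contains a K3 surface with Du Val singularities [T2]. Taro Sano [S2] extended this to all terminal singularities under the same assumption. Theorem 1.2 assumes nothing about $|-K_X|$ and allows all log terminal singularities. It fails for log canonical ones (Example 4.3).

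We deduce it from the following statement.

**Theorem 1.3.** *Let $X$ be a Fano threefold of rank one, $A$ a Weil divisor of degree $1$, and $\mathcal L$ the linear system of a subspace $V\subset H^0(X,A)$ of dimension $n\geq 2$. Suppose that either*

1. *$q\ge2$, or*
2. *$A\sim-K_X$ and the pair $(X,\mathcal L)$ is not canonical.*

*Then $n\le7$, or else $n=8$, $q=1$ and $h^0(X,A)\ge14$.*

The exception occurs on the Mukai–Umemura threefold (Example 4.2).

Prokhorov [P1, P2] and Prokhorov–Reid [PR] studied $\mathbb Q$-Fano threefolds of large genus and index at least $2$. Theorem 1.2 supplies the missing index.

**Corollary 1.4.** *A $\mathbb Q$-Fano threefold of Picard rank one and genus at least $22$ is one of*
$$\mathbb P^3,\quad \mathbb P(1,1,1,2),\quad \mathbb P(1,1,2,3),\quad \mathbb P(1,2,3,5),$$
$$X_2\subset\mathbb P^4,\quad X_4\subset\mathbb P(1,1,1,2,3),\quad X_6\subset\mathbb P(1,1,2,3,5).$$

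**Input of the proof.**

1. Alexeev's minimal model program for a mobile linear system [Al], developed further by Mella [Me], turns $(X,\mathcal L)$ into a Mori fibre space $W\to T$.
2. When $T$ is a point, $W$ is classified by Campana–Flenner [CF] and Takeshi Sano [S1].

**Sketch of the proof.**

3. Every member of $\mathcal L$ is irreducible, a constraint also exploited in [PR]. It therefore suffices to find a surface on which $V$ restricts to a space of dimension at most $6$.
4. If $T$ is a surface, we find one by combining the Hodge index theorem with the absence of $2$-forms on $X$.
5. If $T$ is a point, a large system must have a base point of multiplicity $5$. This leaves one configuration, in which we count fourteen sections of $A$.

Our results do not decide which candidates occur in higher Picard rank, nor do they classify primary threefolds of small genus.

## 2 Preliminaries

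In this section and in §§3.1–3.2, $X$, $A$, $V$ and $\mathcal L$ are as in Theorem 1.3. We write $\varphi\colon X\dashrightarrow\mathbb P^{n-1}$ for the map given by $\mathcal L$. For a divisor $E$ over $X$, we write $v_E$ for its valuation and $a(E;\cdot)$ for its discrepancy.

### 2.1 Degrees and restrictions

Every prime divisor on $X$ has degree at least $1$. Hence every member of $\mathcal L$ is a prime divisor, and $\mathcal L$ has no fixed component.

Let $F\subset X$ be a prime divisor, and let $V|_F$ be the quotient of $V$ by the sections vanishing on $F$. At most one member of $\mathcal L$ contains $F$, so
$$n\le 1+\dim V|_F. \tag{2.1}$$
Equality holds only if $F\in\mathcal L$. We also apply (2.1) to surfaces through a general point of a birational model of $X$, since these are not contracted on $X$.

For a resolution $p\colon Z\to X$ and a $\mathbb Q$-divisor $D$ on $Z$, set $\deg D=\deg p_*D$. This is a fixed positive multiple of $D\cdot(p^*K_X)^2$, so it is non-negative on pseudo-effective divisors. An effective divisor of degree zero is $p$-exceptional and does not move. Thus, for integral $D$,
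$$h^0(Z,D)\ge2\ \Longrightarrow\ \deg D\ge1. \tag{2.2}$$
We always take $Z$ high enough that the birational transform of $\mathcal L$ is free, and denote its class by $L$.

### 2.2 Maps to surfaces

Fano threefolds are rationally connected [Zh], and carry no non-zero regular $2$-form on their smooth locus [GKKP, Theorem 5.1].

**Lemma 2.1.** *Let $\pi\colon Z\to B$ be a surjective morphism from a resolution of $X$ to a smooth projective surface.*

1. *We have $\deg\pi^*K_B\le-1$.*
2. *If $G$ is a divisor on $B$ with $\deg\pi^*G\le1$, then $h^0(B,G)\le3$.*

*Proof.* (1) Suppose that $k=\deg\pi^*K_B\ge0$. Then $p_*\pi^*K_B\sim kA+\tau$ with $\tau$ torsion. Since $A$ is effective, pulling back forms gives non-zero maps
$$\mathcal O(\tau)\to\mathcal O(kA+\tau)\to\Omega^2$$
on the smooth locus of $X$. The cyclic cover defined by $\tau$ is étale in codimension one, so it is again a Fano threefold. It acquires a non-zero $2$-form on its smooth locus, a contradiction.

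(2) The surface $B$ is rational, so its Picard lattice is unimodular. Hence there is an integral divisor $\Theta$ with
$$\Theta\cdot G'=\deg\pi^*G'\qquad\text{for all }G'\in\operatorname{Pic}B.$$
It is nef, and $K_B\cdot\Theta<0$ by (1). In particular $h^0(K_B-\Theta)=0$, and Riemann–Roch gives
$$h^0(\Theta)\ge1+\tfrac12(\Theta^2-K_B\cdot\Theta)>1.$$
By (2.2), $\Theta^2=\deg\pi^*\Theta\ge1$.

Suppose that $h=h^0(G)\ge2$, and let $G_0$ be the mobile part of $|G|$. Then $0\le G_0\cdot\Theta\le1$, so $G_0^2\le1$ by the Hodge index theorem. If $|G_0|$ maps onto a surface, then $h-2\le G_0^2$, so $h\le3$. If it maps onto a curve, then $G_0$ is a sum of $h-1$ members of a pencil, and (2.2) gives $h=2$. ∎

**Corollary 2.2.** *If $n\ge4$, then $\varphi$ is generically finite.*

*Proof.* If the image is a curve, a general member of $\mathcal L$ has at least $n-1$ components, so $n=2$. If it is a surface, apply Lemma 2.1(2) to the hyperplane class on a resolution of the image. ∎

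### 2.3 The Mori fibre space

The divisor $K_Z+L$ is not pseudo-effective. In case (1) of Theorem 1.3 its degree is $1-q<0$. In case (2),
$$K_Z+L\sim\sum_E a(E;X,\mathcal L)\,E$$
is exceptional with a negative coefficient. A pseudo-effective exceptional divisor is effective, by an observation of Lazarsfeld (see [KL]).

The $(K_Z+L)$-minimal model program therefore ends with a Mori fibre space $W\to T$ [BCHM]. Let $\mathcal L_W$ be the transform of $\mathcal L$, with class $L_W$. Then $-(K_W+L_W)$ is ample over $T$.

A free system on a smooth variety is a terminal pair, and the program preserves this property. Thus $(W,\mathcal L_W)$ is terminal. By [Al, Lemma 1.22], $\mathcal L_W$ has finitely many base points, and its general member is smooth and lies in the smooth locus of $W$. In particular $L_W$ is a nef Cartier divisor.

We need the following part of the classification in [CF, S1]. The full list is reproduced in [KNS, Table 1].

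**Theorem 2.3.** *Let $W$ be a $\mathbb Q$-Fano threefold of Picard rank one. Let $L_W$ be a smooth Cartier divisor with $-(K_W+L_W)$ ample and $h^0(L_W)\ge8$. Then either $(W,L_W)=(\mathbb P^3,\mathcal O(2))$, or*
$$L_W\sim aM,\qquad -K_W\sim(a+1)M,\qquad M=\mathcal O(1),$$
*with $(W,a)$ in the table below. Here $e=aM^3$ and $h^0(M)=e+1$.*

| $e$ | $W$ and $a$ |
|---|---|
| 1 | $W_6\subset\mathbb P(1,1,2,3,a)$ with $a=3,4,5$; or $\mathbb P(1,1,2,3)$ with $a=6$ |
| 2 | $W_4\subset\mathbb P(1,1,1,2,a)$ with $a=2,3$; or $\mathbb P(1,1,1,2)$ with $a=4$ |
| 3 | $W_3\subset\mathbb P(1,1,1,1,2)$ with $a=2$; or $\mathbb P^3$ with $a=3$ |
| 4 | $W_2\subset\mathbb P^4$ with $a=2$ |

## 3 A uniform approach in high genus

To prove Theorem 1.3 we assume $n\ge8$. Then $\varphi$ is generically finite.

### 3.1 Fibrations

#### 3.1.1 The base is a curve

A general fibre $F$ is a smooth del Pezzo surface. The Cartier divisor $L_W|_F$ is non-zero, and $-K_F\equiv\lambda L_W|_F$ with $\lambda>1$. So $K_F$ is not primitive, and $(F,L_W|_F)$ is one of
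$$(\mathbb P^2,\mathcal O(1)),\qquad(\mathbb P^2,\mathcal O(2)),\qquad(\mathbb P^1\times\mathbb P^1,\mathcal O(1,1)).$$
Hence $\dim V|_F\le6$, contradicting (2.1).

#### 3.1.2 The base is a surface

A general fibre $f$ avoids the base points and satisfies $0<L_W\cdot f<-K_W\cdot f=2$. Thus $\varphi$ embeds it as a line.

Let $B$ be a smooth projective model of $T$ on which the induced map to the Grassmannian of lines is a morphism. It gives a rank two quotient bundle $V\otimes\mathcal O_B\to\mathcal E$, with $\mathbb P(\mathcal E)$ birational to $X$. The divisor $c=\det\mathcal E$ is nef. It is also big, because the lines sweep out a threefold.

We may assume that $Z$ dominates $\mathbb P(\mathcal E)$. Then $L$ is the pull-back of $\mathcal O(1)$. Writing $\pi\colon Z\to B$, we have
$$K_Z+2L\sim\pi^*(K_B+c)+R,\qquad R\ge0.$$
Hence $\deg\pi^*(K_B+c)\le2-q\le1$. Kawamata–Viehweg vanishing and Lemma 2.1 give
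$$1+\tfrac12(K_B+c)\cdot c=h^0(K_B+c)\le3. \tag{3.1}$$

**Claim.** *Through a general point of $B$ there is an irreducible curve $\Gamma$ with $c\cdot\Gamma\le4$.*

If $(K_B+c)\cdot c>0$, then by (3.1) the system $|K_B+c|$ moves and has $c$-degree at most $4$. Take a component of a member through the point.

Suppose that $(K_B+c)\cdot c\le0$. Successively contract the $(-1)$-curves on which $c$ is trivial. We obtain a smooth rational surface $B_0$ and a nef and big divisor $c_0$ with $(K_{B_0}+c_0)\cdot c_0\le0$. There are two possibilities.

- The divisor $K_{B_0}+c_0$ is nef. Then it is zero by the Hodge index theorem. A line in $\mathbb P^2$, or a general fibre of a $\mathbb P^1$-fibration on $B_0$, has $c_0$-degree at most $3$.
- It is negative on a $K_{B_0}$-negative extremal ray. By construction this ray is not spanned by a $(-1)$-curve. It is therefore spanned by a line in $\mathbb P^2$ or by the fibre of a ruling, of $c_0$-degree at most $2$.

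This proves the claim.

On the normalisation of $\Gamma$, a general section of $\mathcal E$ gives an exact sequence
$$0\to\mathcal O\to\mathcal E\to\det\mathcal E\to0.$$
So $\mathcal E$ has at most $c\cdot\Gamma+2\le6$ sections there. The ruled surface $F$ over $\Gamma$ then has $\dim V|_F\le6$, contradicting (2.1).

### 3.2 The hardest case: the base is a point

Theorem 2.3 now applies. The pair $(\mathbb P^3,\mathcal O(2))$ is excluded by (2.1) for a general plane, so $(W,a)$ is in the table. We may assume that there is a morphism $r\colon Z\to W$.

Let $D_1,\dots,D_m$ be the prime divisors of $X$ that are contracted on $W$, with valuations $v_j$ and degrees $d_j\ge1$. For a divisor $G$ on $W$, let $G_X$ be its birational transform on $X$, which may be zero. Then
$$p_*r^*G=G_X+\sum_j v_j(G)D_j.$$
Put $\alpha=\deg r^*M$. Since $M$ moves, $\alpha\ge1$. Applying the formula to a general $S\in\mathcal L_W$ gives
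$$a\alpha=1+\sum_j v_j(\mathcal L_W)\,d_j. \tag{3.2}$$
As $a\ge2$, some $D=D_j$ is centred at a base point $w$ of $\mathcal L_W$.

#### 3.2.1 The multiplicity of the base point

Let $\mathfrak b\subset\mathcal O_{W,w}$ be the base ideal. Let $b$ be the order of its image in the two-dimensional regular local ring $\mathcal O_{S,w}$. Equivalently, $b$ is the multiplicity at $w$ of the curve cut out by two general members.

By the Hilbert–Burch theorem, an $\mathfrak m$-primary ideal of order $b$ in $\mathcal O_{S,w}$ needs at most $b+1$ generators. Adding the equation of $S$, we get
$$\dim\mathfrak b/\mathfrak m_w\mathfrak b\le b+2.$$
A section in the kernel of $V\to\mathfrak b/\mathfrak m_w\mathfrak b$ has $v_D>v_D(\mathfrak b)$, so the corresponding member on $X$ contains $D$. The kernel therefore has dimension at most one, and
$$b\ge n-3\ge5.$$

Three general members have total intersection number $L_W^3=a^2e\le36$. The point $w$ contributes at least $b^2$. Some intersection points lie outside the base locus, since $\varphi$ is generically finite. It follows that:

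- $b=5$;
- $w$ is the only base point that is the centre of some $D_j$;
- $a^2e>25$, so $(W,a)$ is $(\mathbb P^3,3)$, $(\mathbb P(1,1,1,2),4)$ or $(\mathbb P(1,1,2,3),6)$.

In these three cases $M$ generates $\operatorname{Cl}W$, so all members of $|M|$ are prime.

Suppose that a pencil in $|M|$ passes through $w$, and let $F$ be its general member. Two general members of $\mathcal L_W$ meet $F$ in $ae\le9$ points, counted with multiplicity, and $w$ absorbs at least $5$. So $\varphi(F)$ is a surface of degree at most $4$, and it spans at most a $\mathbb P^5$. This contradicts (2.1).

Hence $e=1$. Thus $W=\mathbb P(1,1,2,3)$, and $w$ is not a base point of the pencil $|M|$.

#### 3.2.2 The divisor over the base point

A general $F\in|M|$ is isomorphic to $\mathbb P(1,2,3)$, and $h^0(F,\mathcal O(6))=7$. By (2.1), we have $n=8$ and $F_X\in\mathcal L$. So $|M|$ transforms into a pencil in $|A|$.

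Let $\Delta\in|M|$ be the member through $w$. The corresponding member on $X$ is the effective divisor
$$\Delta_X+\sum_j\big(v_j(\Delta)-v_j(F)\big)D_j.$$
It has degree one and contains every $D_j$ centred at $w$, so it equals $D$. Thus $D\sim A$, and no other $D_j$ is centred at a base point. Setting $k=v_D(\mathfrak b)$, equation (3.2) becomes
$$6\alpha=1+k. \tag{3.3}$$

Next, $K_W+S+F\sim0$. Transforming this relation to $X$ and taking degrees gives
$$2-q=\sum_j a(D_j;W,S+F)\,d_j. \tag{3.4}$$
The toric pair $(W,F)$ is purely log terminal, and $K_W+F\sim-6M$ is Cartier. Its discrepancies on exceptional divisors are therefore non-negative. For $D_j\ne D$ the centre does not lie in $S$, so its term in (3.4) is non-negative.

Since $w\notin F$, the term of $D$ is $a(D;W,\mathcal L_W)$. This is a positive integer, because $(W,\mathcal L_W)$ is terminal and $w$ is a smooth point. We conclude that
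$$q=1,\qquad a(D;W,\mathcal L_W)=1.$$

Choose local coordinates $x,y,z$ at $w$ with $S=\{z=0\}$. Then $v_D(z)=k$, and $D$ has log discrepancy $k+2$ over $W$. Its log discrepancy for the pair $(W,\{xyz=0\})$ is
$$2-v_D(x)-v_D(y)\le0.$$
So $D$ is a log canonical place of this normal crossing pair, and $v_D$ is the monomial valuation with weights $(1,1,k)$. In particular $k\le b=5$. As $\alpha\ge1$, equation (3.3) forces
$$k=5,\qquad\alpha=1.$$
The equality $\alpha=1$ means that $v_j(F)=0$ for all $j$.

#### 3.2.3 Counting sections

Let $\ell$ be the equation of $F$, and let $h$ be a form of degree $12$ on $\mathbb P(1,1,2,3)$ with $v_D(h)\ge11$. Then $h/\ell^{12}$ is a section of $12F_X-11D\sim A$.

The forms of degree $12$ span a space of dimension $102$. The condition $v_D(h)\ge11$ asks for the vanishing of the coefficients of the monomials $x^iy^jz^l$ with $i+j+5l\le10$. There are $66+21+1=88$ of these. Therefore
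$$h^0(X,A)\ge102-88=14.$$
This completes the proof of Theorem 1.3. ∎

### 3.3 From singular points to linear systems

For an exceptional divisor $E$ over $X$, define the subspace
$$V_E=\{s\in H^0(-K_X)\ :\ v_E(\operatorname{div}s)>a(E;X)\},$$
with the zero section included.

**Lemma 3.1.** *Let $X$ be a singular Fano threefold. One can choose $E$ so that $V_E$ has codimension*

1. *zero, if $X$ is not canonical;*
2. *at most $3$, if $X$ is canonical and not Gorenstein;*
3. *at most $5$, if $X$ is Gorenstein.*

*Proof.* (1) Take $E$ with $a(E;X)<0$.

(2) Let $X'\to X$ be a crepant terminal model. It has the same anticanonical sections and discrepancies as $X$. If $K_{X'}$ were Cartier, then so would be $K_X$, by the relative base point free theorem. Hence $X'$ has a point $P$ of index $r>1$. By Kawamata [Ka], some divisor $E$ centred at $P$ has discrepancy $1/r$.

By the classification of terminal points [Re, §6], the index one cover of $P$ is a hypersurface in $\mathbb C^4$. The group $\mu_r$ acts in one of two ways:

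- with weights $(u,-u,1,0)$ and an invariant equation;
- for $r=4$, with weights $(1,1,3,2)$ and an equation of weight $2$.

In both cases the residue $3$-form has weight $1$. So local sections of $-K_{X'}$ correspond to functions of weight $1$. At most three coordinates have that weight, and removing the linear term imposes at most three conditions.

The $r$-th power of each coordinate is a function on $X'$ vanishing at $P$, so each coordinate has $v_E\ge1/r$. A section without linear term thus has $v_E\ge2/r>a(E;X)$.

(3) Let $P$ be a singular point. It is canonical, since $X$ is Gorenstein and log terminal. If $P$ is not compound Du Val, it is the centre of a divisor $E$ of discrepancy zero [KM, §5.3]. Every section vanishing at $P$ then lies in $V_E$.

Otherwise $P$ is a hypersurface double point. By adjunction, an exceptional component $E$ of the normalised blow-up of $P$ satisfies $a(E;X)\le v_E(\mathfrak m_P)$. So every section in $\mathfrak m_P^2$ lies in $V_E$, and $\dim\mathcal O_{X,P}/\mathfrak m_P^2=5$. ∎

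*Proof of the bounds in Theorem 1.2.* For smooth $X$ we have $g\le12$ by [IP]. Otherwise take $E$ as in Lemma 3.1.

Suppose that $\dim V_E\ge8$. Its linear system is not canonical, so Theorem 1.3 gives $\dim V_E=8$ and $h^0(-K_X)\ge14$. This is impossible, because $V_E$ has codimension at most $5$. Hence $\dim V_E\le7$, and the three cases of the lemma give $h^0(-K_X)\le7$, $10$ and $12$. ∎

## 4 Returning to the database

### 4.1 Extremal examples

The first three bounds of Theorem 1.2 are attained by smooth threefolds of genus $12$ [IP], factorial one-nodal threefolds of genus $10$ [KP], and Takagi's threefolds of genus $8$ with $\frac12(1,1,1)$ points [T1]. The fourth is attained by infinitely many families.

**Example 4.1.** Let $R$ be the homogeneous coordinate ring of the smooth quintic del Pezzo threefold $V_5\subset\mathbb P^6$. For $k\ge3$, choose general $x\in R_1$ and $f\in R_k$, and put
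$$X=\operatorname{Proj}R[y]/(xy-f),\qquad\deg y=k-1.$$
The element $x$ is prime in this ring, and inverting it gives the factorial ring $R[1/x]$. By Nagata's criterion the ring is factorial, so $\operatorname{Cl}X=\mathbb Z\cdot\mathcal O(1)$. Adjunction gives $-K_X=\mathcal O(1)$, and hence
$$h^0(-K_X)=7,\qquad(-K_X)^3=\frac{5k}{k-1}.$$

Geometrically, $X$ is obtained by blowing up the curve $\{x=f=0\}\subset V_5$ and contracting the transform of $\{x=0\}$. That surface is a smooth quintic del Pezzo with normal bundle $\mathcal O(1-k)$, so its discrepancy is $\frac1{k-1}-1$. Thus $X$ is log terminal and not canonical.

**Example 4.2.** Let $X\subset\mathbb P(\operatorname{Sym}^{12}\mathbb C^2\oplus\mathbb C)$ be the Mukai–Umemura threefold [MU]. A maximal torus of $\mathrm{PGL}_2$ acts at the highest weight point with tangent weights $(1,2,3)$. The corresponding weighted blow-up $E$ has discrepancy $5$.

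A basis of eigensections of $-K_X$ has vanishing orders $0,1,\dots,12$ along $E$, with $6$ occurring twice. Hence $\dim V_E=8$, and the exception in Theorem 1.3 cannot be removed.

**Example 4.3.** The projective cone over a polarised K3 surface of genus $g$, with Picard group generated by the polarisation, is log canonical. Its class group is generated by $-K$, and $h^0(-K)=g+2$ is unbounded.

### 4.2 Hilbert series

Among the $39{,}550$ series in the semistable list of the GRDB, $5328$ have genus at least $9$ [BKR, Table 1]. By Theorem 1.2, a primary threefold in this range is Gorenstein, and it is smooth if $g\ge11$. Smooth primary threefolds of genus at least $9$ exist exactly for $g=9,10,12$ [IP]. We obtain:

**Corollary 4.4.** *Exactly three of these $5328$ series belong to primary Fano threefolds: those with empty basket and $g=9,10,12$.*

### 4.3 The threefolds of largest genus

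*Proof of Corollary 1.4.* Riemann–Roch [Re, §10] gives $(-K_X)^3\ge2g-2\ge42$.

First, $\operatorname{Cl}X$ is torsion-free. Otherwise $X$ has a terminal Fano cover of degree at least $2$, étale away from finitely many points. Every terminal Fano threefold satisfies $c_1c_2\le24$ [Re, §10], so $c_1c_2(X)\le12$. This contradicts the inequality $c_1^3<3c_1c_2$, which holds for $\mathbb Q$-Fano threefolds of Picard rank one [LL].

Theorem 1.2 excludes $q=1$. Let $q=2$. If $X$ is not Gorenstein, then $g\le16$ by [PR]. If it is Gorenstein, it is a factorial del Pezzo threefold. Theorem 1.3 then gives $A^3+2=h^0(A)\le7$, so $(-K_X)^3\le40$.

For $q\ge3$, the main theorems of [P1, P2] show that a threefold with $g\geq22$ appears in the following table. The last column is read off from the weights.

| $q$ | $X$ | $g$ |
|---|---|---|
| 3 | $X_2\subset\mathbb P^4$; $X_3\subset\mathbb P(1^4,2)$ | 28; 21 |
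| 4 | $\mathbb P^3$; $X_4\subset\mathbb P(1^3,2,3)$ | 33; 22 |
| 5 | $\mathbb P(1^3,2)$; $X_4\subset\mathbb P(1^2,2^2,3)$ | 32; 21 |
| 6 | $X_6\subset\mathbb P(1^2,2,3,5)$ | 22 |
| 7 | $\mathbb P(1^2,2,3)$ | 29 |
| 8 | $X_6\subset\mathbb P(1,2,3^2,5)$; $X_{10}\subset\mathbb P(1,2,3,5,7)$ | 17; 12 |
| 9 | $X_6\subset\mathbb P(1,2,3,4,5)$ | 18 |
| 11 | $\mathbb P(1,2,3,5)$ | 22 |
| 13, 17, 19 | $\mathbb P(1,3,4,5)$, $\mathbb P(2,3,5,7)$, $\mathbb P(3,4,5,7)$ | $\le18$ |

The entries with $g\ge22$ are the seven in the statement. ∎

## References

- [Al] V. Alexeev, *General elephants of $\mathbb Q$-Fano 3-folds*, Compositio Math. 91 (1994).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [BKR] G. Brown, A. Kasprzyk, M. Reid, *Kawamata bounds for Fano threefolds and the Graded Ring Database*, Nagoya Math. J. 261 (2026), e41.
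- [CF] F. Campana, H. Flenner, *Projective threefolds containing a smooth rational surface with ample normal bundle*, J. Reine Angew. Math. 440 (1993).
- [GKKP] D. Greb, S. Kebekus, S. Kovács, T. Peternell, *Differential forms on log canonical spaces*, Publ. Math. IHÉS 114 (2011).
- [He] L. Heuberger, *$\mathbb Q$-Fano threefolds and Laurent inversion*, arXiv preprint (2022).
- [IP] V. Iskovskikh, Yu. Prokhorov, *Fano varieties*, Encyclopaedia Math. Sci. 47, Springer (1999).
- [Ka] Y. Kawamata, appendix to V. Shokurov, *3-fold log flips*, Russian Acad. Sci. Izv. Math. 40 (1993).
- [KL] J. Kollár, M. Larsen, *Quotients of Calabi–Yau varieties*, Progr. Math. 270 (2009).
- [KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge University Press (1998).
- [KNS] A. L. Knutsen, C. Novelli, A. Sarti, *On varieties which are uniruled by lines*, arXiv:math/0503161.
- [KP] A. Kuznetsov, Yu. Prokhorov, *One-nodal Fano threefolds with Picard number one*, arXiv:2312.13782.
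- [LL] H. Liu, J. Liu, *Kawamata–Miyaoka-type inequality for $\mathbb Q$-Fano varieties with canonical singularities II*, Épijournal Géom. Algébrique 9 (2025).
- [Me] M. Mella, *#-minimal models of uniruled 3-folds*, Math. Z. 242 (2002).
- [Mu] S. Mukai, *New developments in the theory of Fano threefolds: vector bundle method and moduli problems*, Sugaku Expositions 15 (2002).
- [MU] S. Mukai, H. Umemura, *Minimal rational threefolds*, Lecture Notes in Math. 1016 (1983).
- [P1] Yu. Prokhorov, *$\mathbb Q$-Fano threefolds of large Fano index, I*, Doc. Math. 15 (2010).
- [P2] Yu. Prokhorov, *Fano threefolds of large Fano index and large degree*, Sb. Math. 204 (2013).
- [PR] Yu. Prokhorov, M. Reid, *On $\mathbb Q$-Fano 3-folds of Fano index 2*, Adv. Stud. Pure Math. 70 (2016).
- [Re] M. Reid, *Young person's guide to canonical singularities*, Proc. Sympos. Pure Math. 46 (1987).
- [S1] Takeshi Sano, *Classification of non-Gorenstein $\mathbb Q$-Fano $d$-folds of Fano index greater than $d-2$*, Nagoya Math. J. 142 (1996).
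- [S2] Taro Sano, *On deformations of $\mathbb Q$-Fano 3-folds*, J. Algebraic Geom. 25 (2016).
- [T1] H. Takagi, *On classification of $\mathbb Q$-Fano 3-folds of Gorenstein index 2, I, II*, Nagoya Math. J. 167 (2002).
- [T2] H. Takagi, *Classification of primary $\mathbb Q$-Fano threefolds with anti-canonical Du Val K3 surfaces, I*, J. Algebraic Geom. 15 (2006).
- [Zh] Q. Zhang, *Rational connectedness of log $\mathbb Q$-Fano varieties*, J. Reine Angew. Math. 590 (2006).
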